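\documentclass[10pt,reqno]{amsart}

\usepackage{mathtools}
\usepackage{amsthm,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assump}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}

\newcommand{\norm}[2]{\Vert{#1}\Vert_{#2}}
\newcommand{\action}[1]{\langle #1 \rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bphi}{\boldsymbol{\phi}}
\newcommand{\dbar}{\bar{\partial}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
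\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\allowdisplaybreaks

\title[Stationary Navier--Stokes equations with velocities in $L^2$]{Stationary Navier--Stokes equations in the plane with velocities in $L^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study very weak solutions of the stationary Navier--Stokes equations
\[
-\Delta \bu+\Div(\bu\otimes\bu)+\nabla\pi=\Div\bF\quad\text{and}\quad \Div\bu=0
\]
in a planar domain, assuming only that $\bu$ is locally square integrable. If $1<r<\infty$ and $\bF\in L^r_{\mathrm{loc}}$, then we prove that $\bu\in W^{1,r}_{\mathrm{loc}}$. In particular, $\bu$ is smooth whenever the force is smooth. The same holds up to the boundary for the Dirichlet problem in a smooth bounded domain. No smallness is required. It follows that every $L^2$-solution of the unforced equations on the two-dimensional torus is constant, which settles an endpoint case left open by Lemari\'e-Rieusset and by Ashkarian, Bhargava, Gismondi, and Novack.
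\end{abstract}

\maketitle

\section{Introduction}
The subject of this paper is the regularity of steady viscous flows of which we know only that their kinetic energy is finite. Given an open set $\Omega\subset\R^n$, $n\geq2$, and a matrix field $\bF$ on $\Omega$, the stationary Navier--Stokes equations for a velocity $\bu$ and a pressure $\pi$ read
\begin{equation}\label{eq:NS}\tag{$NS$}
\left\{
\begin{alignedat}{2}
-\Delta\bu+\Div(\bu\otimes\bu)+\nabla\pi&=\Div\bF&&\quad\text{in }\Omega,\\
\Div\bu&=0&&\quad\text{in }\Omega.
\end{alignedat}
\right.
\end{equation}
When $\Omega$ is bounded, they may be supplemented by the boundary condition
\begin{equation}\label{eq:BC}\tag{$BC$}
\bu=\bg\quad\text{on }\partial\Omega.
\end{equation}
If all derivatives are moved onto a divergence-free test field, then \eqref{eq:NS} makes sense as soon as $\bu\in L^2_{\mathrm{loc}}$. Solutions in this sense are called \emph{very weak}; see Definition \ref{defn:very-weak}.

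The Lebesgue space which is invariant under the scaling of \eqref{eq:NS} is $L^n$. Gerhardt \cite{G79} treated a critical case when he proved the regularity of $W^{1,2}$-solutions for $n=4$. For $n\geq3$, it is now known that very weak solutions in $L^n$ are smooth if the data are smooth; see Galdi--Simader--Sohr \cite{GSS05}, Kim--Kozono \cite{KK06}, and Kim \cite{K09} for the theory of such solutions. For $n=2$, the corresponding results of Farwig--Galdi--Sohr \cite{FGS06} and Kim \cite{K09} require $\bu\in L^q$ with $q>2$. In high dimensions, finite energy does not imply regularity: Luo \cite{L19} constructed nonconstant $L^2$-solutions with $\bF=0$ on the torus $\T^n$ for $n\geq4$, whereas smooth solutions are constant by the energy identity.

In the plane, $L^2$ is both the critical space and the largest Lebesgue class in which the nonlinear term is defined. Since $\bu\otimes\bu$ is merely integrable, linear estimates for the Stokes system only place $\bu$ in weak $L^2$, which is less than what was assumed. This case has recently been approached from both sides for the unforced equations on $\T^2$. Lemari\'e-Rieusset \cite{LR25} showed that solutions in the Lorentz space $L^{2,1}$ are constant, and Cheskidov--Hou \cite{CH26} extended this to $L^2\cap B^{-1}_{\infty,1}$. If $\bu\otimes\bu$ is interpreted as a renormalized product, then nonconstant solutions exist below $L^2$. They were found in $H^{-1}\cap BMO^{-1}$ in \cite{LR25}, in $\bigcap_{0<\varepsilon<1}(L^{2-\varepsilon}\cap H^{-\varepsilon})$ by Ashkarian--Bhargava--Gismondi--Novack \cite{ABGN25}, and in all Besov spaces of negative order in \cite{CH26}. The authors of \cite{ABGN25} single out $L^2(\T^2)$ as the remaining case and regard nontrivial solutions in this space as conceivable. We also mention that Fujii \cite{F26} has constructed non-unique $L^2$-solutions on the whole plane. By Corollary \ref{cor:uniqueness} below, this phenomenon needs an external force.

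Our aim is to settle the case $\bu\in L^2$, $n=2$. Theorem \ref{thm:main} states that if $1<r<\infty$ and $\bF\in L^r$, then every very weak solution in $L^2$ belongs to $W^{1,r}$, both in the interior and, for $\bg\in W^{1-1/r,r}(\partial\Omega)$, up to a smooth boundary. Hence smooth data give smooth solutions, and the unforced equations have no nonconstant solution in $L^2(\T^2)$.

The starting point of the proof is the treatment of scalar equations with a drift $\mathbf{b}\in L^2(\Omega;\R^2)$ by Kwon \cite{Kw22}. Following an idea of Gerhardt \cite{G79}, he splits $\mathbf{b}$ into a small part and a regular part to obtain the $\varepsilon$-inequality
\begin{equation}\label{eq:Kwon}
\norm{\mathbf{b}\cdot\nabla u}{W^{-1,p}(\Omega)}\leq\varepsilon\norm{\nabla u}{L^p(\Omega)}+C_\varepsilon\norm{u}{L^p(\Omega)},\qquad 2<p<\infty,
\end{equation}
and then applies the Fredholm alternative to the equation and its dual. To use this scheme, we introduce a stream function and regard one factor of the symmetrized nonlinearity as an $L^2$-drift. After localization to the unit disc $\D$, this leads to a linear equation
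\begin{equation}\label{eq:L}\tag{$L$}
\int_\D\nabla w\cdot\nabla\Delta\theta\,dz+8\im\int_\D\partial\sigma\,\partial w\,\dbar^2\theta\,dz=\action{m,\theta}
\end{equation}
for test functions $\theta$ with $\theta=|\nabla\theta|=0$ on $\partial\D$. Here $\partial$ and $\dbar$ are the Wirtinger derivatives, $w,\sigma\in W^{1,2}_0(\D)$ are two cut-offs of the stream function, and $m$ collects the force and lower-order terms. The dual problem is governed by an operator $Id+\cK$, and the splitting behind \eqref{eq:Kwon} shows that $\cK$ is compact on $W^{2,p}_0(\D)$ for $2<p<\infty$.

This does not suffice, because $\partial\sigma\,\partial w$ is only integrable and so we need test functions with $\dbar^2\theta\in L^\infty$. The main new step is the endpoint $\varepsilon$-inequality
\begin{equation}\label{eq:intro-eps}
\norm{\cK\theta}{X}\leq\varepsilon\norm{\theta}{X}+C_\varepsilon\norm{\theta}{W^{2,2}},\qquad\text{where }\norm{\theta}{X}=\norm{\theta}{W^{3,2}}+\norm{\dbar^2\theta}{L^\infty};
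\end{equation}
see Theorem \ref{thm:eps}. H\"older's inequality misses \eqref{eq:intro-eps} by a logarithm. We recover it by using the equation a second time. Since the drift itself solves \eqref{eq:NS}, it is, up to a subcritical term, an $L^1$-superposition of the flows generated by symmetric force dipoles. The leading interaction of two such flows has mean zero on every annulus, because it changes sign under a rotation by a right angle. At the boundary, a reflection takes the place of the rotation. Once $\cK$ is known to be compact on both spaces, the Fredholm alternative gives $w\in W^{2,p'}_0(\D)$.

Several other ingredients have precedents. Duality is a standard tool for very weak solutions; see Lions--Masmoudi \cite{LM01} and Kim \cite{K09}. That a cancellation can yield a bound in $L^\infty\cap W^{1,2}$ in two dimensions is familiar from Wente's inequality \cite{W69}. Mean-zero conditions on spheres also replace a false $L^1$-estimate in the $\Phi$-inequalities conjectured by Maz'ya and proved by Stolyarov \cite{S21}.

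Section \ref{sec:main} fixes the notation and contains the precise statements. The inequality \eqref{eq:intro-eps} is proved in Section \ref{sec:eps} and applied to the problem \eqref{eq:L} in Section \ref{sec:linear}. In Section \ref{sec:completion}, we reduce the Navier--Stokes equations to \eqref{eq:L} and finish the proofs.

\section{Notation and Main result}\label{sec:main}
We identify $\R^2$ with $\C$, so that a vector field is also a complex-valued function. A dot always denotes the real inner product, and $dx$, $dy$, $dz$ all denote two-dimensional Lebesgue measure. The open disc with center $x$ and radius $\rho$ is $B_\rho(x)$, and $\D:=B_1(0)$. With $D_j=\partial/\partial x_j$, we set
\[
\partial:=\tfrac12(D_1-iD_2),\qquad\dbar:=\tfrac12(D_1+iD_2),\qquad\nabla^\perp:=(-D_2,D_1).
\]
Thus for a vector field $h$ and a real function $w$,
\begin{equation}\label{eq:dot}
h\cdot\nabla w=2\re(h\,\partial w).
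\end{equation}
For a matrix field $\bF=(F^{jk})$, we write $(\Div\bF)^j=\sum_kD_kF^{jk}$ and $\bF:\nabla\bphi=\sum_{j,k}F^{jk}D_k\phi^j$.

For $1<q<\infty$, let $q':=q/(q-1)$. The space $W^{k,q}_0$ is the closure of $C_c^\infty$ in the Sobolev space $W^{k,q}$, and $W^{-k,q}:=(W^{k,q'}_0)'$. All Banach spaces are regarded as real, and norms written without a domain are taken over $\D$. ``Smooth'' means $C^\infty$, and $\nu$ is the outer unit normal. The letter $C$ stands for constants that may change from line to line.

\begin{defn}\label{defn:very-weak}
Let $\Omega\subset\R^2$ be open.
\begin{enumerate}
\item Let $\bF\in L^1_{\mathrm{loc}}(\Omega;\R^{2\times2})$. A field $\bu\in L^2_{\mathrm{loc}}(\Omega;\R^2)$ is a \emph{very weak solution} of \eqref{eq:NS} if $\Div\bu=0$ in the sense of distributions and
\begin{equation}\label{eq:very-weak}
\int_\Omega\bu\cdot\Delta\bphi+(\bu\otimes\bu):\nabla\bphi\,dx=\int_\Omega\bF:\nabla\bphi\,dx
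\end{equation}
for all divergence-free $\bphi\in C_c^\infty(\Omega;\R^2)$. On $\T^2$, we use the same definition with smooth periodic test fields.
\item Let $\Omega$ be a smooth bounded domain, $\bF\in L^1(\Omega;\R^{2\times2})$, and $\bg\in L^1(\partial\Omega;\R^2)$. A field $\bu\in L^2(\Omega;\R^2)$ is a \emph{very weak solution} of \eqref{eq:NS}--\eqref{eq:BC} if
\[
\int_\Omega\bu\cdot\Delta\bphi+(\bu\otimes\bu):\nabla\bphi\,dx=\int_\Omega\bF:\nabla\bphi\,dx+\int_{\partial\Omega}\bg\cdot(\nu\cdot\nabla)\bphi\,ds
\]
for all divergence-free $\bphi\in C^\infty(\overline\Omega;\R^2)$ vanishing on $\partial\Omega$, and
\begin{equation}\label{eq:very-weak-div}
\int_\Omega\bu\cdot\nabla\eta\,dx=\int_{\partial\Omega}(\bg\cdot\nu)\eta\,ds\quad\text{for all }\eta\in C^\infty(\overline\Omega).
\end{equation}
\end{enumerate}
\end{defn}

Our main result reads as follows.

\begin{thm}\label{thm:main}
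Let $1<r<\infty$.
\begin{enumerate}
\item[\rm (i)] Let $\Omega\subset\R^2$ be open and $\bF\in L^r_{\mathrm{loc}}(\Omega;\R^{2\times2})$. Then every very weak solution $\bu\in L^2_{\mathrm{loc}}(\Omega;\R^2)$ of \eqref{eq:NS} belongs to $W^{1,r}_{\mathrm{loc}}(\Omega;\R^2)$. If $\bF$ is smooth in $\Omega$, then so is $\bu$.
\item[\rm (ii)] Let $\Omega\subset\R^2$ be a smooth bounded domain, $\bF\in L^r(\Omega;\R^{2\times2})$, and $\bg\in W^{1-1/r,r}(\partial\Omega;\R^2)$. Then every very weak solution $\bu\in L^2(\Omega;\R^2)$ of \eqref{eq:NS}--\eqref{eq:BC} belongs to $W^{1,r}(\Omega;\R^2)$ and has trace $\bg$. If $\bF$ is smooth on $\overline\Omega$ and $\bg$ is smooth, then $\bu$ is smooth on $\overline\Omega$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:uniqueness}
The following uniqueness statements hold.
\begin{enumerate}
\item[\rm (i)] Every very weak solution $\bu\in L^2(\T^2;\R^2)$ of \eqref{eq:NS} with $\bF=0$ is constant.
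\item[\rm (ii)] Every very weak solution $\bu\in L^2(\R^2;\R^2)$ of \eqref{eq:NS} with $\bF=0$ is zero.
\item[\rm (iii)] For each smooth bounded domain $\Omega\subset\R^2$, there is $\delta>0$ such that \eqref{eq:NS}--\eqref{eq:BC} has at most one very weak solution in $L^2(\Omega;\R^2)$ whenever $\norm{\bF}{L^2(\Omega)}+\norm{\bg}{W^{1/2,2}(\partial\Omega)}\leq\delta$.
\end{enumerate}
\end{cor}

\begin{rem*}
(i) Corollary \ref{cor:uniqueness} (i) removes the hypothesis $\bu\in L^{2,1}$ of \cite{LR25} and the hypothesis $\bu\in B^{-1}_{\infty,1}$ of \cite{CH26}. The exponent $2$ cannot be lowered. Below it, \eqref{eq:very-weak} has no meaning, and for the renormalized notion of solution the conclusion is false by \cite{ABGN25}.

(ii) In Corollary \ref{cor:uniqueness} (iii), only the data are assumed to be small. The solutions may a priori have any size.

(iii) Corollary \ref{cor:uniqueness} (i) does not follow from the uniqueness theorems for the evolution problem in $C([0,T];L^n)$. Although these are sometimes quoted for $n=2$, their proofs need $n\geq3$; see the discussions in \cite{LR25,CH26}. We make no claim about the evolution problem.
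\end{rem*}

\section{An $\varepsilon$-inequality for the dual of the problem \eqref{eq:L}}\label{sec:eps}
In this section and the next, we work in $\D$ and fix $2<p<\infty$. We use three spaces of real functions:
\begin{align*}
\cT&:=\{\theta\in C^\infty(\overline\D):\theta=|\nabla\theta|=0\text{ on }\partial\D\},\\
X&:=\{\theta\in W^{3,2}(\D)\cap W^{2,2}_0(\D):\dbar^2\theta\in L^\infty(\D;\C)\},\\
Y&:=W^{2,p}_0(\D).
\end{align*}
With the norm in \eqref{eq:intro-eps}, $X$ is a Banach space. We have $C_c^\infty(\D)\subset\cT\subset X\subset Y$, and the last inclusion is continuous and dense. Note that
\[
4\dbar^2\theta=D_{11}\theta-D_{22}\theta+2iD_{12}\theta,
\]
so only the trace-free part of the Hessian is required to be bounded.

We rely on the classical theory of the clamped plate, due to Agmon--Douglis--Nirenberg \cite{ADN59} and Boggio; see \cite[Chapter 2]{GGS10}.

\begin{thm}\label{thm:plate}
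For $1<q<\infty$ and every integer $k\geq2$, the operator $\Delta^2$ is an isomorphism from $W^{k,q}(\D)\cap W^{2,q}_0(\D)$ onto $W^{k-4,q}(\D)$. On smooth functions, its inverse is given by the Green function
\begin{equation}\label{eq:Boggio}
G(x,z)=\frac1{16\pi}\left(|x-z|^2\log\frac{|x-z|^2}{|1-x\bar z|^2}+(1-|x|^2)(1-|z|^2)\right).
\end{equation}
\end{thm}

For a vector field $h\in L^q(\D;\C)$, let $\cG h\in W^{3,q}(\D)\cap W^{2,q}_0(\D)$ be the solution of $\Delta^2\cG h=\Div h$. By uniqueness, $\cG h$ does not depend on $q$. We have $\cG h\in\cT$ if $h\in C_c^\infty(\D;\C)$, and
\begin{equation}\label{eq:G-weak}
\int_\D\nabla w\cdot\nabla\Delta\cG h\,dz=\int_\D h\cdot\nabla w\,dz\quad\text{for }h\in L^2(\D;\C),\ w\in W^{1,2}_0(\D).
\end{equation}
Next, for $m\in Y'$, let $v_m\in W^{2,p'}_0(\D)$ be the solution of $\Delta^2v_m=-m$. The Sobolev embedding theorem gives $v_m\in W^{1,s}_0(\D)$ with $s:=2p/(p-2)>2$, and integration by parts gives
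\begin{equation}\label{eq:v-m}
\action{m,\theta}=-\int_\D\Delta v_m\,\Delta\theta\,dz=\int_\D\nabla v_m\cdot\nabla\Delta\theta\,dz\quad\text{for }\theta\in X.
\end{equation}

For $\alpha\in\C$ and distinct points $x,z\in\overline\D$, define
\[
k_\alpha(x,z):=\partial_z\re\big(\alpha\,\dbar_x^2G(x,z)\big)\quad\text{and}\quad k^0_\alpha(\xi):=\frac1{16\pi}\,\partial_\xi\re\big(\alpha\,\xi/\bar\xi\big),\quad \xi\neq0.
\]
Both kernels are real-linear in $\alpha$. They satisfy
\begin{equation}\label{eq:kernel-size}
|k_\alpha(x,z)|\leq\frac{C|\alpha|}{|x-z|},\qquad|\nabla_xk_\alpha(x,z)|\leq\frac{C|\alpha|}{|x-z|^2},
\end{equation}
and, for $x\in\D$,
\begin{equation}\label{eq:kernel-interior}
|k_\alpha(x,z)-k^0_\alpha(z-x)|\leq\frac{C|\alpha|}{1-|x|}.
\end{equation}
To see this, write $G=\frac1{16\pi}|x-z|^2\log|x-z|^2+R$. Since $\dbar^2(|\xi|^2\log|\xi|^2)=\xi/\bar\xi$, the first term contributes $k^0_\alpha(z-x)$, which is homogeneous of degree $-1$. On $\overline\D\times\overline\D$, we have
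\[
\max\{|x-z|,1-|x|\}\leq|1-x\bar z|\leq2.
\]
In a derivative of order $l\geq3$ of $|x-z|^2\log|1-x\bar z|^2$, at least one derivative falls on the logarithm. Hence the derivatives of $R$ of order $l=3,4$ are bounded by $C|1-x\bar z|^{2-l}$, which proves \eqref{eq:kernel-size} and \eqref{eq:kernel-interior}.

If $h\in L^2(\D;\C)$, then for almost every $x\in\D$ and all $\alpha\in\C$,
\begin{equation}\label{eq:representation}
\re\big(\alpha\,\dbar^2\cG h(x)\big)=-2\re\int_\D k_\alpha(x,z)h(z)\,dz,
\end{equation}
and the integral converges absolutely. For $h\in C_c^\infty(\D;\C)$, this follows by differentiating $\cG h=\int_\D G(\cdot,z)\Div h(z)\,dz$ twice, integrating by parts, and using \eqref{eq:dot}. The general case follows by density, because convolution with $|z|^{-1}$ is bounded on $L^2(\D)$.

We now decompose $\D$ dyadically around a point $x\in\D\setminus\{0\}$. Put $d:=1-|x|$ and $\nu:=x/|x|$. For integers $j\geq0$, let
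\[
\rho_j:=2^{1-j},\qquad\widehat A_j:=B_{\rho_j}(x)\setminus B_{\rho_j/2}(x),\qquad A_j:=\widehat A_j\cap\D,
\]
and define real subspaces of $\C$ by
\[
V_j:=\begin{cases}\C&\text{if }\rho_j\leq4d,\\ \R\nu^2&\text{if }\rho_j>4d.\end{cases}
\]
The next proposition contains the cancellation on which the paper rests. If the absolute values were placed inside the integrals, then the sum would diverge logarithmically as $y\to x$.

\begin{prop}\label{prop:cancellation}
There is an absolute constant $C$ with the following property. Let $x\in\D\setminus\{0\}$, $y\in\D\setminus\{x\}$, $\alpha,\beta\in\C$, and $c_j\in V_j$ for $j\geq0$. Then for every $N\geq0$,
\[
\sum_{j\geq N}\left|\im\int_{A_j}c_j\,k_\alpha(x,z)\,k_\beta(y,z)\,dz\right|\leq C|\alpha||\beta|\Big(\sup_j|c_j|\Big)\min\left\{1,\frac{\rho_N}{|x-y|}\right\}.
\]
\end{prop}

\begin{proof}
We may assume that $|\alpha|,|\beta|,|c_j|\leq1$. For $a,b\in\overline\D$, write
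\[
Q_j(a,b):=\im\int_{A_j}c_j\,k_\alpha(a,z)\,k_\beta(b,z)\,dz
\]
whenever $a\notin\overline{A_j}$. By \eqref{eq:kernel-size},
\begin{equation}\label{eq:Q-trivial}
|Q_j(x,y)|\leq\frac C{\rho_j}\int_{B_{\rho_j}(x)}\frac{dz}{|y-z|}\leq C\min\left\{1,\frac{\rho_j}{|x-y|}\right\},
\end{equation}
and likewise $|Q_j(x,x)|\leq C$. The convex set $\overline\D\cap B_{\rho_j/4}(x)$ has distance at least $\rho_j/4$ from $A_j$. Hence \eqref{eq:kernel-size} and the mean value theorem give
\begin{equation}\label{eq:Q-Lipschitz}
|Q_j(a,b)-Q_j(x,x)|\leq C\,\frac{|a-x|+|b-x|}{\rho_j}\quad\text{for }a,b\in\overline\D\cap B_{\rho_j/4}(x).
\end{equation}
We claim that
\begin{equation}\label{eq:Q-diagonal}
|Q_j(x,x)|\leq C\min\{\rho_j/d,\,d/\rho_j\}.
\end{equation}
This is clear if $d<\rho_j\leq4d$.

Suppose that $\rho_j\leq d$. Then $A_j=\widehat A_j$. The function $\re(\alpha\xi/\bar\xi)$ changes sign when $\xi$ is replaced by $i\xi$, so the chain rule gives $k^0_\alpha(i\xi)=ik^0_\alpha(\xi)$. Therefore $k^0_\alpha k^0_\beta$ changes sign under $\xi\mapsto i\xi$, and
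\[
\int_{A_j}k^0_\alpha(z-x)\,k^0_\beta(z-x)\,dz=0.
\]
By \eqref{eq:kernel-size} and \eqref{eq:kernel-interior}, this integrand differs from $k_\alpha(x,z)k_\beta(x,z)$ by at most $C/(\rho_jd)$ on $A_j$. Thus $|Q_j(x,x)|\leq C\rho_j/d$.

Suppose next that $\rho_j>4d$. Since $|\nu-x|=d$, by \eqref{eq:Q-Lipschitz} it is enough to show that $Q_j(\nu,\nu)=0$. For $z\in\D$, the function $G(\cdot,z)$ and its gradient vanish on $\partial\D$. Its Hessian at the point $\nu$ is therefore $\Pi(z)\,\nu\otimes\nu$, where
\[
\Pi(z):=\frac{d^2}{dt^2}G(t\nu,z)\Big|_{t=1}.
\]
It follows that $k_\alpha(\nu,z)=\frac14\re(\alpha\nu^2)\,\partial\Pi(z)$, and similarly for $\beta$. As $c_j\in\R\nu^2$, the number $Q_j(\nu,\nu)$ is a real multiple of
\[
\int_{A_j}\im\big((2\nu\,\partial\Pi)^2\big)\,dz=-2\int_{A_j}(\nu\cdot\nabla\Pi)\,\big((i\nu)\cdot\nabla\Pi\big)\,dz.
\]
The reflection across the line $\R\nu$ preserves $A_j$, and it preserves $\Pi$ by \eqref{eq:Boggio}. Under this reflection, the first factor in the last integral is even and the second is odd. So the integral vanishes, and \eqref{eq:Q-diagonal} is proved.

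Summing \eqref{eq:Q-trivial} over $j\geq N$ gives the bound $C\rho_N/|x-y|$. To get the bound $C$, we use \eqref{eq:Q-trivial} when $\rho_j\leq4|x-y|$, and \eqref{eq:Q-Lipschitz} and \eqref{eq:Q-diagonal} otherwise:
\[
\sum_{j\geq0}|Q_j(x,y)|\leq C\sum_{\rho_j\leq4|x-y|}\frac{\rho_j}{|x-y|}+C\sum_{\rho_j>4|x-y|}\frac{|x-y|}{\rho_j}+C\sum_{j\geq0}\min\left\{\frac{\rho_j}d,\frac d{\rho_j}\right\}.
\]
Each of these sums is bounded by an absolute constant.
\end{proof}

To apply Proposition \ref{prop:cancellation}, we approximate $\dbar^2\theta$ on $A_j$ by a constant in $V_j$. The boundary conditions on $\theta$ make this possible.

\begin{prop}\label{prop:oscillation}
Let $\theta\in X$ and $x\in\D\setminus\{0\}$. Then there are $c_j\in V_j$ such that
\[
\sup_j|c_j|\leq\norm{\theta}{X}\quad\text{and}\quad\sum_{j\geq0}\rho_j^{-2}\int_{A_j}|\dbar^2\theta-c_j|^2\,dz\leq C\norm{\theta}{X}^2,
\]
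where $C$ is an absolute constant.
\end{prop}

\begin{proof}
Extend $\dbar^2\theta$ to a function $S\in W^{1,2}(\R^2;\C)$ with $\norm{\nabla S}{L^2(\R^2)}\leq C\norm{\theta}{X}$. After composing $S$ with the nearest-point projection onto a closed disc, we may assume that $|S|\leq\norm{\theta}{X}$. Let $S_j$ be the mean of $S$ over $\widehat A_j$, and let $c_j$ be the orthogonal projection of $S_j$ onto $V_j$. Then $|c_j|\leq\norm{\theta}{X}$. The Poincar\'e inequality on the disjoint annuli $\widehat A_j$ gives
\begin{equation}\label{eq:Poincare}
\sum_{j\geq0}\rho_j^{-2}\int_{\widehat A_j}|S-S_j|^2\,dz\leq C\norm{\nabla S}{L^2(\R^2)}^2\leq C\norm{\theta}{X}^2.
\end{equation}
This takes care of the indices with $\rho_j\leq4d$, for which $c_j=S_j$.

For the other indices, consider
\[
\kappa(z):=\im\big(\bar z^2\,\dbar^2\theta(z)\big)=\tfrac12\,z\cdot\big(\nabla^2\theta(z)(iz)\big),\qquad z\in\D.
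\]
Since $\nabla\theta\in W^{2,2}(\D;\R^2)$ has zero trace, so does its angular derivative $\nabla^2\theta(z)(iz)$. Hence $\kappa\in W^{1,2}_0(\D)$ and $\norm{\nabla\kappa}{L^2}\leq C\norm{\theta}{X}$. Extend $\kappa$ by zero. If $\rho_j>4d$, then the set $\{z\in\widehat A_j:(z-x)\cdot\nu>\rho_j/4\}$ lies outside $\D$ and occupies a fixed fraction of $\widehat A_j$. The Poincar\'e inequality therefore yields
\begin{equation}\label{eq:kappa}
\rho_j^{-2}\int_{\widehat A_j}\kappa^2\,dz\leq C\int_{\widehat A_j}|\nabla\kappa|^2\,dz.
\end{equation}
For such $j$ and $z\in A_j$, the distance from $S(z)$ to $V_j$ is $|\im(\bar\nu^2S(z))|$, and $|z^2-\nu^2|\leq4\rho_j$. Consequently,
\[
|S-c_j|\leq|S-S_j|+|\im(\bar\nu^2S)|\leq|S-S_j|+|\kappa|+4\rho_j\norm{\theta}{X}\quad\text{on }A_j.
\]
The assertion follows from \eqref{eq:Poincare}, \eqref{eq:kappa}, and $\sum_j|A_j|=\pi$.
\end{proof}

We impose the following condition on the stream function $\sigma$ of the drift. It says that, up to a subcritical term, $\nabla^\perp\sigma$ solves a Stokes system whose force is the divergence of a symmetric integrable matrix field.

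\begin{assump}\label{assump:drift}
The function $\sigma$ belongs to $W^{1,2}_0(\D)$, and there are $f\in L^1(\D;\C)$ and $m_0\in Y'$ such that
\begin{equation}\label{eq:structure}
\int_\D\nabla\sigma\cdot\nabla\Delta\theta\,dz=\re\int_\D f\,\dbar^2\theta\,dz+\action{m_0,\theta}\quad\text{for all }\theta\in\cT.
\end{equation}
\end{assump}

For $\theta\in Y$, define
\[
\cK\theta:=\cG\big({-4i}\,\partial\sigma\,\dbar^2\theta\big).
\]
This makes sense because $\partial\sigma\,\dbar^2\theta\in L^q(\D;\C)$ with $q=2p/(p+2)\in(1,2)$. By \eqref{eq:dot} and \eqref{eq:G-weak},
\begin{equation}\label{eq:K-weak}
\int_\D\nabla w\cdot\nabla\Delta\cK\theta\,dz=8\im\int_\D\partial\sigma\,\partial w\,\dbar^2\theta\,dz\quad\text{for }\theta\in X,\ w\in W^{1,2}_0(\D).
\end{equation}

\begin{thm}\label{thm:eps}
Under Assumption \ref{assump:drift}, the following hold.
\begin{enumerate}
\item[\rm (i)] $\cK$ is a compact operator on $Y$.
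\item[\rm (ii)] $\cK$ maps $X$ into $X$, and for each $\varepsilon>0$ there is a constant $C_\varepsilon$, independent of $\theta$, such that
\begin{equation}\label{eq:eps}
\norm{\cK\theta}{X}\leq\varepsilon\norm{\theta}{X}+C_\varepsilon\norm{\theta}{W^{2,2}}\quad\text{for all }\theta\in X.
\end{equation}
In particular, $\cK$ is a compact operator on $X$.
\end{enumerate}
\end{thm}

\begin{proof}
Given $\varepsilon>0$, choose $b_\varepsilon\in L^\infty(\D;\C)$ with $\norm{\partial\sigma-b_\varepsilon}{L^2}\leq\varepsilon$.

(i) Let $q=2p/(p+2)$. By Theorem \ref{thm:plate} and the embedding $W^{3,q}(\D)\subset W^{2,p}(\D)$, the operator $\cG:L^q(\D;\C)\to Y$ is bounded. Put $\cK_\varepsilon\theta:=\cG(-4ib_\varepsilon\dbar^2\theta)$. Then H\"older's inequality gives
\[
\norm{\cK\theta-\cK_\varepsilon\theta}{Y}\leq C\varepsilon\norm{\theta}{Y}.
\]
The operator $\cK_\varepsilon$ is bounded from $Y$ into $W^{3,p}(\D)\cap Y$, so it is compact on $Y$. Thus $\cK$ is a norm limit of compact operators.

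(ii) Let $\theta\in X$ and $S:=\dbar^2\theta$. By Theorem \ref{thm:plate},
\begin{equation}\label{eq:eps-Sobolev}
\norm{\cK\theta}{W^{3,2}}\leq C\norm{S\,\partial\sigma}{L^2}\leq C\varepsilon\norm{S}{L^\infty}+C\norm{b_\varepsilon}{L^\infty}\norm{S}{L^2}.
\end{equation}

To estimate $\dbar^2\cK\theta$ in $L^\infty$, we first derive a formula for the drift. Let $v:=v_{m_0}\in W^{1,s}_0(\D)$ be as in \eqref{eq:v-m}. Take $\theta=\cG h$ with $h\in C_c^\infty(\D;\C)$ in \eqref{eq:structure}. By \eqref{eq:dot}, \eqref{eq:G-weak}, \eqref{eq:v-m}, and \eqref{eq:representation},
\[
2\re\int_\D h\,\partial(\sigma-v)\,dz=-2\re\int_\D\int_\D k_{f(y)}(y,z)\,h(z)\,dz\,dy.
\]
The double integral converges absolutely by \eqref{eq:kernel-size}. Since $h$ is an arbitrary complex-valued test function,
\begin{equation}\label{eq:drift-formula}
\partial\sigma(z)=\partial v(z)-\int_\D k_{f(y)}(y,z)\,dy\quad\text{for almost every }z\in\D.
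\end{equation}

Now let $x\neq0$ be a point at which \eqref{eq:representation} holds for $h=-4iS\,\partial\sigma$, and let $|\alpha|=1$. Then
\[
\re\big(\alpha\,\dbar^2\cK\theta(x)\big)=-8\im\int_\D k_\alpha(x,z)\,\partial\sigma(z)\,S(z)\,dz.
\]
Fix $N\geq1$, put $\rho:=\rho_N$, and take the constants $c_j$ from Proposition \ref{prop:oscillation}. By \eqref{eq:drift-formula} and Fubini's theorem on each $A_j$, the right-hand side equals $-8(I_1+I_2+I_3-I_4)$, where
\begin{align*}
I_1&:=\im\int_{\D\setminus B_\rho(x)}k_\alpha(x,z)\,\partial\sigma(z)\,S(z)\,dz,\\
I_2&:=\sum_{j\geq N}\im\int_{A_j}k_\alpha(x,z)\,\partial\sigma(z)\,(S(z)-c_j)\,dz,\\
I_3&:=\sum_{j\geq N}\im\int_{A_j}c_j\,k_\alpha(x,z)\,\partial v(z)\,dz,\\
I_4&:=\sum_{j\geq N}\int_\D\left(\im\int_{A_j}c_j\,k_\alpha(x,z)\,k_{f(y)}(y,z)\,dz\right)dy.
\end{align*}
From \eqref{eq:kernel-size}, we get
\[
|I_1|\leq C\rho^{-1}\norm{\nabla\sigma}{L^2}\norm{S}{L^2}.
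\]
The Cauchy--Schwarz inequality and Proposition \ref{prop:oscillation} give
\[
|I_2|\leq C\sum_{j\geq N}\norm{\nabla\sigma}{L^2(A_j)}\,\rho_j^{-1}\norm{S-c_j}{L^2(A_j)}\leq C\norm{\nabla\sigma}{L^2(\D\cap B_\rho(x))}\norm{\theta}{X}.
\]
Since $s>2$, H\"older's inequality gives
\[
|I_3|\leq C\norm{\theta}{X}\int_{\D\cap B_\rho(x)}\frac{|\nabla v(z)|}{|x-z|}\,dz\leq C\rho^{1-2/s}\norm{\nabla v}{L^s}\norm{\theta}{X}.
\]
Finally, Proposition \ref{prop:cancellation} with $\beta=f(y)$ gives
\begin{align*}
|I_4|&\leq C\norm{\theta}{X}\int_\D|f(y)|\min\left\{1,\frac\rho{|x-y|}\right\}dy\\
&\leq C\left(\norm{f}{L^1(\D\cap B_{\sqrt\rho}(x))}+\sqrt\rho\,\norm{f}{L^1}\right)\norm{\theta}{X}.
\end{align*}
Because $|\nabla\sigma|^2$ and $|f|$ are integrable, the coefficients of $\norm{\theta}{X}$ in the last three estimates tend to zero as $N\to\infty$, uniformly in $x$. Hence we can choose $N$, independently of $\theta$, $x$, and $\alpha$, so that
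\[
\norm{\dbar^2\cK\theta}{L^\infty}\leq\varepsilon\norm{\theta}{X}+C\rho_N^{-1}\norm{\nabla\sigma}{L^2}\norm{\theta}{W^{2,2}}.
\]
Together with \eqref{eq:eps-Sobolev}, this proves that $\cK\theta\in X$ and, after renaming $\varepsilon$, that \eqref{eq:eps} holds.

A bounded sequence in $X$ has a subsequence that converges in $W^{2,2}(\D)$. Applying \eqref{eq:eps} to differences, with $\varepsilon$ arbitrarily small, we see that the image of this subsequence is a Cauchy sequence in $X$. So $\cK$ is compact on $X$.
\end{proof}

\section{Regularity of solutions of the problem \eqref{eq:L}}\label{sec:linear}
The goal of this section is the following linear regularity theorem.

\begin{thm}\label{thm:linear}
Let $2<p<\infty$, let $\sigma$ satisfy Assumption \ref{assump:drift}, and let $m\in Y'$. If $w\in W^{1,2}_0(\D)$ satisfies \eqref{eq:L} for all $\theta\in\cT$, then $w\in W^{2,p'}_0(\D)$.
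\end{thm}

Two auxiliary facts are needed. The first allows us to use every element of $X$ as a test function.

\begin{prop}\label{prop:test}
Let $w\in W^{1,2}_0(\D)$, $f\in L^1(\D;\C)$, and $m\in Y'$. If
\begin{equation}\label{eq:test}
\int_\D\nabla w\cdot\nabla\Delta\theta\,dz=\re\int_\D f\,\dbar^2\theta\,dz+\action{m,\theta}
\end{equation}
holds for all $\theta\in\cT$, then it holds for all $\theta\in X$.
\end{prop}

\begin{proof}
Let $X_0$ be the subspace of all $\theta\in X$ that satisfy \eqref{eq:test}. It has the following closure property: if $\theta_l\in X_0$, $\theta_l\to\theta$ in $W^{3,2}(\D)$, and $\sup_l\norm{\dbar^2\theta_l}{L^\infty}<\infty$, then $\theta\in X_0$. Indeed, in this situation $\theta_l\to\theta$ in $Y$ and $\dbar^2\theta_l\to\dbar^2\theta$ weakly-$*$ in $L^\infty$. We use this property three times.

First, mollification shows that $X_0$ contains every element of $X$ with compact support in $\D$.

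Second, let $(\rho,t)$ be polar coordinates, and let $a\in W^{3,2}(0,1)$ vanish on $(0,1/2)$ and satisfy $a(1)=a'(1)=0$. Then $a$ is the limit in $W^{3,2}(0,1)$ of smooth functions $a_l$ that vanish on $(0,1/4)$. Subtracting $a_l(1)+a_l'(1)(\rho-1)$ times a fixed cut-off function, we may also arrange that $a_l(1)=a_l'(1)=0$. Since $W^{3,2}(0,1)\subset C^2([0,1])$, it follows that $a(\rho)\cos kt$ and $a(\rho)\sin kt$ belong to $X_0$ for every integer $k$.

Third, let $\theta\in X$ be arbitrary, and set
\[
\theta_l(z):=\frac1{2\pi}\int_0^{2\pi}\mathcal F_l(t)\,\theta(e^{it}z)\,dt,
\]
where $\mathcal F_l$ is the Fej\'er kernel. Then $\theta_l\in X$, $\norm{\dbar^2\theta_l}{L^\infty}\leq\norm{\dbar^2\theta}{L^\infty}$, and $\theta_l\to\theta$ in $W^{3,2}(\D)$. Let $\eta\in C_c^\infty(\D)$ be radial and equal to $1$ on $B_{1/2}(0)$. Since $\theta_l$ and $\nabla\theta_l$ are bounded, $\eta\theta_l$ is a compactly supported element of $X$. Since $\theta_l$ is a trigonometric polynomial in the angle, $(1-\eta)\theta_l$ is a finite sum of functions of the second kind. Hence $\theta_l\in X_0$, and so $\theta\in X_0$.
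\end{proof}

The second fact is a standard consequence of the Fredholm alternative \cite[Theorem 6.6]{B11}. We include the short argument.

\begin{prop}\label{prop:Fredholm}
Let $X\subset Y$ be a continuous and dense inclusion of Banach spaces, so that $Y'\subset X'$. Let $\cK$ be a compact operator on $Y$ whose restriction to $X$ is a compact operator on $X$. If $\ell\in X'$ and $\ell\circ(Id+\cK)\in Y'$, then $\ell\in Y'$.
\end{prop}

\begin{proof}
Let $N_X\subset N_Y$ be the kernels of $Id+\cK$ in $X$ and $Y$. Let $N_{Y'}\subset N_{X'}$ be the kernels of the two adjoint operators. The Fredholm alternative gives
\[
\dim N_{Y'}\leq\dim N_{X'}=\dim N_X\leq\dim N_Y=\dim N_{Y'}<\infty.
\]
Hence $N_X=N_Y$ and $N_{X'}=N_{Y'}$. The functional $m:=\ell\circ(Id+\cK)\in Y'$ vanishes on $N_X=N_Y$. By the Fredholm alternative in $Y$, there is $\ell_1\in Y'$ with $\ell_1\circ(Id+\cK)=m$. Then $\ell-\ell_1\in N_{X'}=N_{Y'}\subset Y'$.
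\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
By Proposition \ref{prop:test} with $f=8i\,\partial\sigma\,\partial w$, the identity \eqref{eq:L} holds for all $\theta\in X$. Define $\ell\in X'$ by
\[
\action{\ell,\theta}:=\int_\D\nabla w\cdot\nabla\Delta\theta\,dz.
\]
In view of \eqref{eq:K-weak}, the identity \eqref{eq:L} says that $\ell\circ(Id+\cK)=m$ on $X$. Theorem \ref{thm:eps} and Proposition \ref{prop:Fredholm} show that $\ell\in Y'$. By \eqref{eq:v-m}, the function $v_\ell\in W^{2,p'}_0(\D)$ satisfies
\[
\int_\D\nabla(w-v_\ell)\cdot\nabla\Delta\theta\,dz=0\quad\text{for all }\theta\in X.
\]
Taking $\theta=\cG h$ with $h\in C_c^\infty(\D;\C)$ and using \eqref{eq:G-weak}, we obtain $\nabla w=\nabla v_\ell$. Both functions lie in $W^{1,2}_0(\D)$, so $w=v_\ell$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:completion}
It remains to bring the Navier--Stokes equations into the form \eqref{eq:L}. If $\bu=\nabla^\perp\psi$ and $\bphi=\nabla^\perp\varphi$, then $\bu\cdot\Delta\bphi=\nabla\psi\cdot\nabla\Delta\varphi$ and
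\begin{align*}
(\bu\otimes\bu):\nabla\bphi&=\big((D_1\psi)^2-(D_2\psi)^2\big)D_{12}\varphi-D_1\psi\,D_2\psi\,(D_{11}\varphi-D_{22}\varphi)\\
&=8\im\big((\partial\psi)^2\,\dbar^2\varphi\big).
\end{align*}
So \eqref{eq:very-weak} becomes
\begin{equation}\label{eq:stream}
\int_\Omega\nabla\psi\cdot\nabla\Delta\varphi\,dx+8\im\int_\Omega(\partial\psi)^2\,\dbar^2\varphi\,dx=\int_\Omega\bF:\nabla\nabla^\perp\varphi\,dx.
\end{equation}
Under a conformal map, the principal parts of the two terms on the left are multiplied by the same positive factor. This lets us treat interior points and boundary points together.

\begin{prop}\label{prop:first-step}
Let $1<r<2$. In the setting of Theorem \ref{thm:main} {\rm(i)}, we have $\bu\in W^{1,r}_{\mathrm{loc}}(\Omega;\R^2)$. In the setting of Theorem \ref{thm:main} {\rm(ii)} with $\bg=0$, we have $\bu\in W^{1,r}_0(\Omega;\R^2)$.
\end{prop}

\begin{proof}
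We use the results of Sections \ref{sec:eps} and \ref{sec:linear} with $p=r'$.

\emph{Step 1: Passage to the disc.} Fix a point $x_0\in\Omega$ or, in the second setting, $x_0\in\overline\Omega$. If $x_0\in\Omega$, let $\omega=B$ be a disc centered at $x_0$ whose closure lies in $\Omega$. Then $\bu=\nabla^\perp\psi$ in $\omega$ for some $\psi\in W^{1,2}(\omega)$.

If $x_0\in\partial\Omega$, choose a small disc $B$ centered at $x_0$ and a smooth simply connected domain $\omega\subset\Omega$ such that $\omega\cap B=\Omega\cap B$ and $B\setminus\overline\Omega$ is connected. By \eqref{eq:very-weak-div} with $\bg=0$, the extension of $\bu$ by zero is divergence-free in $\R^2$. It therefore equals $\nabla^\perp\psi$ for some $\psi\in W^{1,2}_{\mathrm{loc}}(\R^2)$. After subtracting a constant, we have $\psi=0$ in $B\setminus\overline\Omega$, and so the trace of $\psi$ vanishes on $B\cap\partial\omega$.

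In both cases, let $\Phi:\D\to\omega$ be a conformal bijection. By the Kellogg--Warschawski theorem \cite[Chapter 3]{P92}, it extends to a smooth diffeomorphism of $\overline\D$ onto $\overline\omega$. Put
\[
J:=|\Phi'|^2,\qquad\Psi:=\psi\circ\Phi\in W^{1,2}(\D),\qquad U:=\Phi^{-1}(B\cap\overline\omega).
\]
By a \emph{cut-off function}, we mean a function $\zeta\in C^\infty(\overline\D)$ whose support is a compact subset of $U$. For such $\zeta$, the function $\zeta\Psi$ and the components of $\Psi\nabla\zeta$ belong to $W^{1,2}_0(\D)$.

Let $\Theta\in\cT$ have support in $U$, and let $\varphi:=\Theta\circ\Phi^{-1}$, extended by zero. Then $\nabla^\perp\varphi$ is an admissible test field in Definition \ref{defn:very-weak}, so \eqref{eq:stream} holds. The chain rule gives
\[
(\partial\psi)\circ\Phi=\frac{\partial\Psi}{\Phi'},\qquad(\Delta\varphi)\circ\Phi=\frac{\Delta\Theta}J,\qquad(\dbar^2\varphi)\circ\Phi=\frac{\dbar^2\Theta-a\,\dbar\Theta}{(\overline{\Phi'})^2},
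\]
where $a:=\overline{\Phi''/\Phi'}$. The Jacobian of $\Phi$ is $J$, and the Dirichlet integral is conformally invariant. Hence \eqref{eq:stream} and $\bF\in L^r(\omega;\R^{2\times2})$ imply that
\begin{equation}\label{eq:disc}
\left|\int_\D\nabla\Psi\cdot\nabla\Big(\frac{\Delta\Theta}J\Big)dz+8\im\int_\D(\partial\Psi)^2\,\frac{\dbar^2\Theta-a\,\dbar\Theta}J\,dz\right|\leq C\norm{\Theta}{Y}.
\end{equation}

\emph{Step 2: Localization.} Let $\zeta$ be a cut-off function, let $\theta\in\cT$, and take $\Theta=J\zeta\theta$. Then
\[
\frac{\Delta\Theta}J=\zeta\Delta\theta+P_1\theta\quad\text{and}\quad\frac{\dbar^2\Theta-a\,\dbar\Theta}J=\zeta\,\dbar^2\theta+P_2\theta,
\]
where $P_1$ and $P_2$ are first-order operators with coefficients in $C^\infty(\overline\D)$. Since $\Psi\nabla\zeta$ has zero trace, integration by parts shows that the first integral in \eqref{eq:disc} equals
\[
\int_\D\nabla(\zeta\Psi)\cdot\nabla\Delta\theta\,dz+\int_\D\big(\Div(\Psi\nabla\zeta)+\nabla\Psi\cdot\nabla\zeta\big)\Delta\theta\,dz+\int_\D\nabla\Psi\cdot\nabla P_1\theta\,dz.
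\]
The last two terms are bounded by $C\norm{\Psi}{W^{1,2}}\norm{\theta}{W^{2,2}}$. Moreover, since $p>2$,
\[
\int_\D|\partial\Psi|^2|P_2\theta|\,dz\leq C\norm{\nabla\Psi}{L^2}^2\norm{\theta}{W^{1,\infty}}\leq C\norm{\nabla\Psi}{L^2}^2\norm{\theta}{Y}.
\]
We conclude that for every cut-off function $\zeta$, there is $m_\zeta\in Y'$ such that
\begin{equation}\label{eq:localized}
\int_\D\nabla(\zeta\Psi)\cdot\nabla\Delta\theta\,dz+8\im\int_\D\zeta\,(\partial\Psi)^2\,\dbar^2\theta\,dz=\action{m_\zeta,\theta}\quad\text{for all }\theta\in\cT.
\end{equation}

\emph{Step 3: Application of Theorem \ref{thm:linear}.} Choose cut-off functions $\zeta$ and $\chi$ such that $\zeta=1$ near $\Phi^{-1}(x_0)$ and $\chi=1$ near the support of $\zeta$. Set
\[
\sigma:=\chi\Psi\quad\text{and}\quad w:=\zeta\Psi.
\]
The identity \eqref{eq:localized} for $\chi$ shows that $\sigma$ satisfies Assumption \ref{assump:drift} with $f=8i\chi(\partial\Psi)^2$ and $m_0=m_\chi$. Next, we have
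\[
\zeta(\partial\Psi)^2=\partial\sigma\,\partial w-\Psi\,\partial\sigma\,\partial\zeta.
\]
The last term belongs to $L^{p'}(\D;\C)$, because $p'<2$ and $\Psi\in L^q(\D)$ for every finite $q$. Hence the identity \eqref{eq:localized} for $\zeta$ shows that $w$ satisfies \eqref{eq:L} for some $m\in Y'$.

Theorem \ref{thm:linear} now gives $w\in W^{2,r}_0(\D)$. Thus there is a neighborhood $O$ of $x_0$ such that $\bu\in W^{1,r}(\Omega\cap O;\R^2)$, with zero trace on $\partial\Omega\cap O$ if $x_0\in\partial\Omega$. A covering argument finishes the proof.
\end{proof}

The rest of the argument is subcritical. It uses the $L^q$-theory of the Stokes system in the following form; see \cite[Theorem IV.6.1]{Ga11}.

\begin{thm}\label{thm:Stokes}
Let $\Omega\subset\R^2$ be a smooth bounded domain and $1<q<\infty$. Suppose that $\bF\in L^q(\Omega;\R^{2\times2})$, $\bg\in W^{1-1/q,q}(\partial\Omega;\R^2)$, and $\int_{\partial\Omega}\bg\cdot\nu\,ds=0$. Then there is exactly one divergence-free $\bv\in W^{1,q}(\Omega;\R^2)$ with trace $\bg$ such that
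\[
\int_\Omega(\nabla\bv+\bF):\nabla\bphi\,dx=0
\]
for all divergence-free $\bphi\in C_c^\infty(\Omega;\R^2)$. For every integer $k\geq0$ for which the right-hand side below is finite, we have
\[
\norm{\bv}{W^{k+1,q}(\Omega)}\leq C(k,q,\Omega)\left(\norm{\bF}{W^{k,q}(\Omega)}+\norm{\bg}{W^{k+1-1/q,q}(\partial\Omega)}\right).
\]
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(i) The case $r<2$ is contained in Proposition \ref{prop:first-step}. If $r\geq2$, then that proposition applies with every exponent in $(1,2)$, and so $\bu\in L^q_{\mathrm{loc}}$ for all $q<\infty$. Hence $\bF-\bu\otimes\bu\in L^r_{\mathrm{loc}}$. By \eqref{eq:stream}, any local stream function satisfies $\Delta^2\psi\in W^{-2,r}_{\mathrm{loc}}$. Interior elliptic regularity gives $\psi\in W^{2,r}_{\mathrm{loc}}$, that is, $\bu\in W^{1,r}_{\mathrm{loc}}$.

If $\bF$ is smooth, then $\bu\in W^{1,4}_{\mathrm{loc}}$. Since $W^{k,4}_{\mathrm{loc}}$ is an algebra for $k\geq1$, the same argument shows that $\bu\in W^{k,4}_{\mathrm{loc}}$ implies $\bu\in W^{k+1,4}_{\mathrm{loc}}$. Hence $\bu$ is smooth.

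(ii) Taking $\eta=1$ in \eqref{eq:very-weak-div}, we get $\int_{\partial\Omega}\bg\cdot\nu\,ds=0$. Theorem \ref{thm:Stokes} therefore provides a divergence-free $\bv\in W^{1,r}(\Omega;\R^2)$ with trace $\bg$. Integration by parts shows that $\bw:=\bu-\bv$ is a very weak solution with zero boundary data and with $\bF$ replaced by
\[
\widetilde\bF:=\bF+\nabla\bv-\bw\otimes\bv-\bv\otimes\bw-\bv\otimes\bv.
\]
If $r<2$, then $\bv\in L^{2r/(2-r)}(\Omega;\R^2)$, and H\"older's inequality gives $\widetilde\bF\in L^r(\Omega;\R^{2\times2})$. By Proposition \ref{prop:first-step}, $\bw\in W^{1,r}_0(\Omega;\R^2)$, which is the assertion.

If $r\geq2$, then by the case just proved, $\bu\in W^{1,q}(\Omega;\R^2)$ for all $1<q<2$, and its trace is $\bg$. In particular, $\bF-\bu\otimes\bu\in L^r(\Omega;\R^{2\times2})$, and $\bu$ solves the Stokes problem with data $\bF-\bu\otimes\bu$ and $\bg$. Existence in $W^{1,r}$ and uniqueness in $W^{1,q}$ show that $\bu\in W^{1,r}(\Omega;\R^2)$. For smooth data, Theorem \ref{thm:Stokes} and induction give $\bu\in W^{k,4}(\Omega;\R^2)$ for all $k$.
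\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:uniqueness}]
(i) By periodizing compactly supported test fields, we see that the periodic lift of $\bu$ is a very weak solution in $\R^2$. It is smooth by Theorem \ref{thm:main} (i). Taking $\bphi=\bu$ in \eqref{eq:very-weak} on $\T^2$ gives $\int_{\T^2}|\nabla\bu|^2\,dx=0$.

(ii) Again $\bu$ is smooth. A $C^1$-solution of the unforced equations in $\R^2$ that belongs to $L^q(\R^2;\R^2)$ for some $1<q<\infty$ is zero; see Zhang \cite[Corollary 1.3]{Z15}.

(iii) Let $\bu$ be a very weak solution. By Theorem \ref{thm:main} (ii), $\bu\in W^{1,2}(\Omega;\R^2)$, so the equation may be tested with divergence-free fields in $W^{1,2}_0(\Omega;\R^2)$. Let $\bv$ be a divergence-free extension of $\bg$ with $\norm{\bv}{W^{1,2}(\Omega)}\leq C\delta$, and test with $\bw=\bu-\bv$. Since $\int_\Omega((\bu\cdot\nabla)\bw)\cdot\bw\,dx=0$, we obtain
\[
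\norm{\nabla\bw}{L^2(\Omega)}\leq\norm{\bF+\nabla\bv}{L^2(\Omega)}+\norm{\bv}{L^4(\Omega)}\norm{\bu}{L^4(\Omega)}\leq C\delta\left(1+\norm{\bu}{W^{1,2}(\Omega)}\right).
\]
Hence $\norm{\bu}{W^{1,2}(\Omega)}\leq C\delta$ if $\delta$ is small. If $\bu_1$ and $\bu_2$ are two very weak solutions, then testing the difference of their equations with $\bu_1-\bu_2$ gives
\[
\norm{\nabla(\bu_1-\bu_2)}{L^2(\Omega)}\leq\norm{\bu_1\otimes\bu_1-\bu_2\otimes\bu_2}{L^2(\Omega)}\leq C\delta\norm{\nabla(\bu_1-\bu_2)}{L^2(\Omega)}.
\]
Here $C$ depends only on $\Omega$, so $\bu_1=\bu_2$ once $C\delta<1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADN59}
S.~Agmon, A.~Douglis, and L.~Nirenberg, \emph{Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions. I}, Comm. Pure Appl. Math. \textbf{12} (1959), 623--727.

\bibitem{ABGN25}
E.~Ashkarian, A.~Bhargava, N.~Gismondi, and M.~Novack, \emph{Intermittent singular solutions of the stationary 2D Navier--Stokes equations in sharp Sobolev spaces}, arXiv:2506.00841.

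\bibitem{B11}
H.~Brezis, \emph{Functional analysis, Sobolev spaces and partial differential equations}, Springer, New York, 2011.

\bibitem{CH26}
A.~Cheskidov and H.~Hou, \emph{On non-uniqueness of mild solutions and stationary singular solutions to the Navier--Stokes equations}, arXiv:2603.03666.

\bibitem{FGS06}
R.~Farwig, G.~P. Galdi, and H.~Sohr, \emph{Very weak solutions and large uniqueness classes of stationary Navier--Stokes equations in bounded domains of $\mathbb{R}^2$}, J. Differential Equations \textbf{227} (2006), 564--580.

\bibitem{F26}
M.~Fujii, \emph{Non-unique $L^2$ solutions to the stationary Navier--Stokes equations on the whole plane}, arXiv:2608.17456.

\bibitem{Ga11}
G.~P. Galdi, \emph{An introduction to the mathematical theory of the Navier--Stokes equations. Steady-state problems}, second ed., Springer, New York, 2011.

\bibitem{GSS05}
G.~P. Galdi, C.~G. Simader, and H.~Sohr, \emph{A class of solutions to stationary Stokes and Navier--Stokes equations with boundary data in $W^{-1/q,q}$}, Math. Ann. \textbf{331} (2005), 41--74.

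\bibitem{GGS10}
F.~Gazzola, H.-C. Grunau, and G.~Sweers, \emph{Polyharmonic boundary value problems}, Lecture Notes in Mathematics, vol. 1991, Springer, Berlin, 2010.

\bibitem{G79}
C.~Gerhardt, \emph{Stationary solutions to the Navier--Stokes equations in dimension four}, Math. Z. \textbf{165} (1979), 193--197.

\bibitem{K09}
H.~Kim, \emph{Existence and regularity of very weak solutions of the stationary Navier--Stokes equations}, Arch. Ration. Mech. Anal. \textbf{193} (2009), 117--152.

\bibitem{KK06}
H.~Kim and H.~Kozono, \emph{A removable isolated singularity theorem for the stationary Navier--Stokes equations}, J. Differential Equations \textbf{220} (2006), 68--84.

\bibitem{Kw22}
H.~Kwon, \emph{Elliptic equations in divergence form with drifts in $L^2$}, Proc. Amer. Math. Soc. \textbf{150} (2022), 3415--3429.

\bibitem{LR25}
P.~G. Lemari\'e-Rieusset, \emph{Highly singular (frequentially sparse) steady solutions for the 2D Navier--Stokes equations on the torus}, J. Funct. Anal. \textbf{288} (2025); arXiv:2402.07534.

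\bibitem{LM01}
P.-L. Lions and N.~Masmoudi, \emph{Uniqueness of mild solutions of the Navier--Stokes system in $L^N$}, Comm. Partial Differential Equations \textbf{26} (2001), 2211--2226.

\bibitem{L19}
X.~Luo, \emph{Stationary solutions and nonuniqueness of weak solutions for the Navier--Stokes equations in high dimensions}, Arch. Ration. Mech. Anal. \textbf{233} (2019), 701--747.

\bibitem{P92}
Ch.~Pommerenke, \emph{Boundary behaviour of conformal maps}, Springer, Berlin, 1992.

\bibitem{S21}
D.~Stolyarov, \emph{Fractional integration of summable functions: Maz'ya's $\Phi$-inequalities}, arXiv preprint, 2021.

\bibitem{W69}
H.~C. Wente, \emph{An existence theorem for surfaces of constant mean curvature}, J. Math. Anal. Appl. \textbf{26} (1969), 318--344.

\bibitem{Z15}
G.~Zhang, \emph{Liouville theorems for stationary flows of shear thickening fluids in 2D}, Ann. Acad. Sci. Fenn. Math. \textbf{40} (2015); numbering as in arXiv:1206.5446.

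\end{thebibliography}

\end{document}
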